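# Hodge theory on $M_{g,n}$ without boundary conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the algebraic Hodge cohomology $H^q(M,\Omega^p)$ of the moduli space of smooth pointed curves of genus $g$, and of each of its finite étale covers, agrees with the logarithmic Hodge cohomology of a compactification for $p+q\le g-3$. In this range the Hodge-to-de Rham spectral sequence degenerates. In the stable range we obtain the analogue of Mumford's conjecture for Hodge cohomology.

## §1. Introduction and Results

Let $M_{g,n}$ be the moduli stack of smooth $n$-pointed complex curves of genus $g\ge2$, and let $M\to M_{g,n}$ be a finite étale cover. Restriction of logarithmic forms from a normal crossing compactification gives maps

$$\rho^{p,q}:\operatorname{Gr}_F^pH^{p+q}(M,\mathbb C)\longrightarrow H^q(M,\Omega^p_M),\tag{1}$$

where $F$ is the Hodge filtration of [Deligne71]. All coherent cohomology in this paper is algebraic. Thus classes on the right of (1) may have poles of any order along the boundary.

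**1.1 Main Theorem.** *For every finite étale cover $M\to M_{g,n}$, the map $\rho^{p,q}$ is an isomorphism if $p+q\le g-3$, and is injective if $p+q=g-2$.*

The logarithmic Hodge-to-de Rham spectral sequence degenerates at $E_1$ and maps to that of $M$. Hence:

**1.2 Corollary.** *In the spectral sequence $H^q(M,\Omega^p)\Rightarrow H^{p+q}(M,\mathbb C)$, every differential starting in total degree at most $g-3$ vanishes. For $k\le g-3$,*

$$\sum_{p+q=k}\dim H^q(M,\Omega^p)=\dim H^k(M,\mathbb C).$$

In degrees at most $(2g-2)/3$, the ring $H^*(M_{g,n},\mathbb C)$ is freely generated by the classes $\kappa_i$ and $\psi_j$, by [MW07], [Looijenga96] and the stability range in [Wahl13, 1.1]. These classes are algebraic and (1) is multiplicative, so we obtain:

**1.3 Corollary.** *Suppose $p+q\le\min\{g-3,\,(2g-2)/3\}$. Then $H^q(M_{g,n},\Omega^p)=0$ for $p\ne q$. For $p=q$ it is the degree $p$ part of the polynomial ring*

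$$\mathbb C[\kappa_1,\kappa_2,\dots,\psi_1,\dots,\psi_n],\qquad \deg\kappa_i=i,\quad\deg\psi_j=1.$$

For example, $H^q(M_g,\mathcal O)=0$ for $g\ge7$ and $0<q\le(2g-2)/3$. Theorem 1.1 also applies to level structures. If the subgroup defining $M$ contains the Torelli group, then $H^1(M,\mathbb C)=0$ for $g\ge 3$ by [Hain95], so $H^1(M,\mathcal O)=0$ for $g\ge4$.

The problem of determining the groups $H^q(M,\Omega^p)$ has been approached from two sides. Kawazumi [Kawazumi94], working analytically, mapped Gel'fand–Fuks cohomology to the $(p,p)$-cohomology of a dressed moduli space. He identified the stable image with the algebra of $\kappa$ classes. Favale, Pirola and Torelli [FPT20], answering a question of Biswas, proved that $H^0(M_{g,n},\Omega^1)=0$ for $g\ge5$, and asked about forms of higher degree. Their theorem was extended to certain covers in [FNPT22].

There is also a general principle for smooth varieties that have a normal compactification with boundary of codimension $c$: Hodge theory survives in degrees below $c-1$. See [Ohsawa87] and [BK89], and [Lan16] for the related higher Koecher principle on Shimura varieties. The Satake boundary of $M_g$ has codimension two for all $g\ge3$, so this principle reaches only degree zero. Theorem 1.1 gives the range that a boundary of codimension $g-1$ would give.

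Our proof is an induction on boundary strata, in the spirit of [AC98], carried out for local cohomology. It rests on the positivity of cotangent lines, in the form proved by Keel [Keel99]. The use of this positivity together with a vanishing theorem on $\overline M_{g,n}$ goes back to Hacking's proof of rigidity [Hacking08].

The bound $g-3$ cannot be raised to $g-2$ in general, since $H^1(M_3,\mathcal O)$ is infinite dimensional; see §6.

## §2. Proof of Main Theorem

We first set up the notation and state three vanishing results, from which we deduce Theorem 1.1. Their proofs occupy §§3–5.

**2.1 Root stacks.** Fix an integer $r\ge1$. It serves only to accommodate covers, and for $M=M_{g,n}$ one can take $r=1$. We now allow any $(g,n)$ with $2g-2+n>0$.

Consider the logarithmic structure on $\overline M_{g,n}$ generated by the local branches of the boundary and by the $n$ tangent lines at the markings, the latter with their zero sections. Let $X_{g,n}$ be its stack of $r$-th roots [BV12]; for the boundary alone see [MO05]. Concretely, we replace each local smoothing parameter of a node by its $r$-th root, and we adjoin an $r$-th root of each cotangent line. From now on $\psi_i$ denotes this root, a line bundle on $X_{g,n}$.

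The Deligne–Mumford stack $X_{g,n}$ is smooth, connected and proper, with the same projective coarse space as $\overline M_{g,n}$. Its reduced boundary $\Delta$ has normal crossings, and $X_{g,n}\setminus\Delta$ is a gerbe over $M_{g,n}$. Forgetful and gluing maps pull each generator of the logarithmic structure back to a product of generators, so they lift to the stacks $X_{g,n}$.

For a stable graph $\Gamma$, let $S_\Gamma\subset X_{g,n}$ be the corresponding reduced locally closed stratum. The gluing map

$$\xi:X_\Gamma:=\prod_vX_{g(v),n(v)}\longrightarrow X_{g,n}$$

is a proper étale surjection onto the normalization of $\overline{S_\Gamma}$. It need not be representable. In characteristic zero, pullback along such a map is nevertheless injective on coherent cohomology, by the trace. If $\Gamma$ has $e$ edges, residues give an exact sequence

$$0\to\Omega^1_{X_\Gamma}(\log)\to\xi^*\Omega^1_{X_{g,n}}(\log)\to\mathcal O^{\oplus e}\to0.\tag{2}$$

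Here and below, $(\log)$ refers to the whole boundary.

**2.2 Negative bundles.** The induction requires auxiliary marked points, which are allowed to collide with each other and with the original ones. For $m\ge0$ let $\pi:X_{g,n+m}\to X_{g,n}$ forget the last $m$ points, and put

$$U^m_{g,n}=\pi^{-1}(X_{g,n}\setminus\Delta),\qquad Y_\Gamma=\pi^{-1}(S_\Gamma).$$

For $1\le i\le m$ let $\omega_i$ be the pullback to $X_{g,n+m}$ of the bundle $\psi_{n+i}$ on $X_{g,n+i}$.

A *monomial* is a tensor product, possibly empty and with repetitions allowed, of bundles $\psi_i$ and their pullbacks under forgetful maps. A vector bundle is *finite* if it comes from a representation of the fundamental group with finite image. Torsion line bundles are finite.

A bundle on $X_{g,n+m}$ is *semi-negative over $X_{g,n}$* if it has the form

$$\mathcal F=V\otimes(\omega_1\otimes\dots\otimes\omega_m\otimes\Psi)^{-1},\tag{3}$$

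with $V$ finite and $\Psi$ a monomial. It is *negative over $X_{g,n}$* if, in addition, $\Psi$ has a factor $\pi^*\psi_j$ for some $j\le n$.

For $W$ open and $Y$ locally closed, write

$$\mathbf H^j(W,\mathcal F)=\bigoplus_{p+q=j}H^q\bigl(W,\Omega^p(\log)\otimes\mathcal F\bigr),\qquad
\mathbf H^j_Y(\mathcal F)=\bigoplus_{p+q=j}H^q_Y\bigl(\Omega^p(\log)\otimes\mathcal F\bigr).$$

If $Y$ is closed in $W$, there is an exact sequence

$$\mathbf H^j_Y(\mathcal F)\to\mathbf H^j(W,\mathcal F)\to\mathbf H^j(W\setminus Y,\mathcal F)\to\mathbf H^{j+1}_Y(\mathcal F).\tag{4}$$

If $Y$ has a finite stratification and $\mathbf H^j$ with supports in each stratum vanishes, then $\mathbf H^j_Y$ vanishes.

On the compactification we have the following, proved in §3.

**2.3 Theorem.** *Let $V$ be a finite bundle on $X_{g,n}$, and let $\Psi$ be a monomial having one of the bundles $\psi_1,\dots,\psi_n$ of $X_{g,n}$ as a factor. Then*

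$$\mathbf H^j(X_{g,n},V\otimes\Psi^{-1})=0\quad\text{for }j<3g-3+n.$$

Set $c(g)=\max(g-1,0)$. The counterpart of Theorem 2.3 on the open moduli space is:

**2.4 Theorem.** *For every $m\ge0$ and every bundle $\mathcal F$ on $X_{g,n+m}$ that is negative over $X_{g,n}$,*

$$\mathbf H^j(U^m_{g,n},\mathcal F)=0\quad\text{for }j<m+c(g).$$

The two are linked by the observation that a pole along a stratum produces a negative twist at every vertex. For a stable graph $\Gamma$ with $e\ge1$ edges, put

$$c(\Gamma)=e+\sum_vc(g(v)).$$

Since $g-1=e+\sum_v(g(v)-1)$, we have

$$c(\Gamma)\ge\max(g-1,1).\tag{5}$$

**2.5 Proposition.** *Let $\Gamma$ be a stable graph of type $(g,n)$ with at least one edge. Assume that Theorem 2.4 holds for $(0,3)$ and for each vertex type $(g(v),n(v))$ of $\Gamma$. If $\mathcal F$ on $X_{g,n+m}$ is semi-negative over $X_{g,n}$, then*

$$\mathbf H^j_{Y_\Gamma}(\mathcal F)=0\quad\text{for }j<m+c(\Gamma).$$

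We prove Proposition 2.5 in §4, and Theorem 2.4 in §5. When $m=0$, every finite bundle is semi-negative. Therefore (5) gives:

**2.6 Corollary.** *If $V$ is a finite bundle on $X_{g,n}$, then $\mathbf H^j_\Delta(V)=0$ for $j<g-1$.*

*Proof of Theorem 1.1.* Choose $r$ so that the $r$-th power of every Dehn twist acts trivially on the fibre of $M\to M_{g,n}$. Near a boundary point, the local monodromy is generated by Dehn twists. So the cover extends to a finite étale cover $\overline M$ of the $r$-th root stack of $\overline M_{g,n}$ along its boundary. This is a smooth normal crossing compactification of $M$.

Let $V$ be the direct image of $\mathcal O_{\overline M}$, pulled back to $X_{g,n}$. It is a finite bundle. Pulling back to a gerbe with finite stabilizers does not change coherent cohomology. Hence the restriction map

$$\mathbf H^j(X_{g,n},V)\longrightarrow\mathbf H^j(X_{g,n}\setminus\Delta,V)$$

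is the direct sum, over $p+q=j$, of the maps

$$H^q(\overline M,\Omega^p(\log))\longrightarrow H^q(M,\Omega^p).$$

These are the maps $\rho^{p,q}$. (The degeneration theorem of [Deligne71] applies to the stack $\overline M$; see the remark after Lemma 3.1.) By (4) and Corollary 2.6, they are injective for $j<g-1$ and surjective for $j+1<g-1$. ∎

## §3. Vanishing on the compactification

We use four published results.

**(a)** [Keel99, 0.4]. On the universal curve $\overline M_{g,n+1}\to\overline M_{g,n}$, the relative dualizing sheaf twisted by the $n$ sections is nef and big. Every subvariety on which it is not big lies in the boundary of $\overline M_{g,n+1}$.

This sheaf is the last cotangent line. By symmetry the same holds for every cotangent line. It also holds on $\overline M_{1,1}$, where the cotangent line has positive degree. In particular, monomials are nef.

**(b)** Nakamaye's theorem [Lazarsfeld04, 10.3.5]. If $L$ is nef and big on a smooth projective variety, its augmented base locus is the union of the positive dimensional subvarieties $T$ with $L^{\dim T}\cdot T=0$.

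**(c)** Logarithmic Akizuki–Nakano vanishing [AMPW23]. Let $Z$ be smooth and projective, $D$ a simple normal crossing divisor, and $A$ an ample $\mathbb Q$-divisor whose fractional part is supported on $D$. Then

$$H^q\bigl(Z,\Omega^p(\log D)(-\lceil A\rceil)\bigr)=0\quad\text{for }p+q<\dim Z.$$

**(d)** [KV04, 2.1], [Kresch09, 4.4]. A smooth proper complex Deligne–Mumford stack with projective coarse space receives a finite surjection from a smooth projective scheme.

**3.1 Lemma.** *Let $X$ be a connected stack as in (d), with a normal crossing divisor $\Delta$. Let $f:Z\to X$ be a generically finite surjection from a smooth projective variety, such that $D=f^{-1}(\Delta)_{\mathrm{red}}$ has normal crossings. For every vector bundle $\mathcal F$ on $X$, the pullback*

$$H^q(X,\Omega^p(\log\Delta)\otimes\mathcal F)\to H^q(Z,\Omega^p(\log D)\otimes f^*\mathcal F)$$

*is injective.*

*Proof.* Let $N=\dim X$, and let $\alpha\ne0$ be a class on the left. By Serre duality there is

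$$\beta\in H^{N-q}\bigl(X,\Omega^{N-p}(\log\Delta)(-\Delta)\otimes\mathcal F^*\bigr)$$

with $\alpha\beta\ne0$ in $H^N(X,\Omega^N)=H^{2N}(X,\mathbb C)$. Since $f^*\Delta\ge D$, the class $\beta$ pulls back to a class with values in $\Omega^{N-p}(\log D)(-D)\otimes f^*\mathcal F^*$. The map $f$ has positive degree, so $f^*\alpha\cdot f^*\beta=f^*(\alpha\beta)\ne0$. ∎

Such an $f$ always exists, by (d) and resolution of singularities. With $\mathcal F=\mathcal O$, the lemma shows that the logarithmic Hodge-to-de Rham spectral sequence of $X$ injects at $E_1$ into that of $Z$, and hence degenerates.

*Proof of Theorem 2.3.* We may assume $3g-3+n>0$. Apply (d) to a finite étale cover trivializing $V$. This gives a smooth projective variety $Z_0$ and a finite surjection $Z_0\to X_{g,n}$ along which $V$ becomes trivial. Let $L$ be a divisor representing the pullback of $\Psi$, and let $D_0$ be the preimage of $\Delta$.

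The bundle $\Psi$ is the product of some $\psi_i$ and a nef bundle. By (a), $L$ is nef, and $L^{\dim T}\cdot T>0$ for every subvariety $T\not\subset D_0$. By (b), there are $k>0$ and an ample divisor $A$ such that the base locus of $|kL-A|$ lies in $D_0$.

Choose a sequence of blowups $\mu:Z\to Z_0$, with centres over $D_0$, that resolves this linear system and makes $D=\mu^{-1}(D_0)_{\mathrm{red}}$ a simple normal crossing divisor. Then

$$\mu^*(kL-A)\sim H+B,$$

where $H$ is base point free and $B$ is effective and supported on $D$. Choose an effective exceptional $\mathbb Q$-divisor $E$ such that $\mu^*A-E$ is ample. For $l\ge k$, the divisor

$$\mu^*L-\frac{B+E}{l}\ \sim_{\mathbb Q}\ \frac{(l-k)\mu^*L+H+(\mu^*A-E)}{l}\tag{6}$$

is ample. For large $l$, the round-up of the left side is $\mu^*L$. By (c),

$$H^q\bigl(Z,\Omega^p(\log D)(-\mu^*L)\bigr)=0\quad\text{for }p+q<3g-3+n.$$

Now apply Lemma 3.1. ∎

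## §4. Local cohomology along a stratum

Here we prove Proposition 2.5. Fix $\Gamma$, with $e\ge1$ edges, and write $Y=Y_\Gamma$.

Consider a curve parametrized by $Y$. Over each edge $a$ of $\Gamma$ it has a chain of nodes, which merge into one node when the auxiliary points are forgotten. In suitable étale local coordinates, the smoothing parameter of $a$ pulls back to the product of the smoothing parameters of this chain:

$$\pi^*t_a=x_{a,0}\,x_{a,1}\cdots x_{a,b_a}.\tag{7}$$

In the remaining coordinates $\pi$ is a projection. This familiar description on $\overline M_{g,n+m}$ is unchanged by taking $r$-th roots. Thus $\pi$ is flat, and $Y$ is regularly embedded of codimension $e$. Its normal bundle $\mathcal N$ is pulled back from that of $S_\Gamma$.

**4.1 Lemma.** *Let $\mathcal G$ be a vector bundle on $X_{g,n+m}$. If*

$$H^{q-e}\bigl(Y,\mathcal G|_Y\otimes\det\mathcal N\otimes\operatorname{Sym}^k\mathcal N\bigr)=0$$

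*for all $k\ge0$, then $H^q_Y(\mathcal G)=0$.*

*Proof.* For a regular embedding of codimension $e$, the only nonzero local cohomology sheaf of $\mathcal G$ is

$$\mathcal H^e_Y(\mathcal G)=\varinjlim_k\ \mathcal Ext^e(\mathcal O/I_Y^k,\mathcal G).$$

The transition maps are injective, with successive quotients $\mathcal G|_Y\otimes\det\mathcal N\otimes\operatorname{Sym}^k\mathcal N$. Cohomology commutes with this direct limit. ∎

The stack $Y$ is singular, so we next resolve its structure sheaf. A *refinement of $\Gamma$ with $b$ bridges* is a stable graph $\Gamma'$ of type $(g,n+m)$ obtained as follows. Subdivide the edges of $\Gamma$ by inserting $b$ vertices of genus zero, the bridges. Then distribute the $m$ auxiliary legs, putting $m_v\ge0$ on each old vertex $v$ and $m_\beta\ge1$ on each bridge $\beta$.

The preimage of $Y$ in $X_{\Gamma'}$ is

$$P_{\Gamma'}=\prod_vU^{m_v}_{g(v),n(v)}\times\prod_\beta U^{m_\beta-1}_{0,3}.\tag{8}$$

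Here $U^{m_\beta-1}_{0,3}=X_{0,m_\beta+2}$. The three base markings of a bridge are its two nodes and its first auxiliary point. On every factor the auxiliary points keep their original order.

**4.2 Lemma.** *Let $\mathcal E$ be a vector bundle on $Y$. If $H^{q-b}(P_{\Gamma'},\xi^*\mathcal E)=0$ for every $b\ge0$ and every refinement $\Gamma'$ with $b$ bridges, then $H^q(Y,\mathcal E)=0$.*

*Proof.* The structure sheaf of a normal crossing hypersurface has the resolution

$$0\to\mathcal O/(x_0\cdots x_s)\to\bigoplus_i\mathcal O/(x_i)\to\bigoplus_{i<i'}\mathcal O/(x_i,x_{i'})\to\cdots.\tag{9}$$

By (7), $Y$ is locally the product of a smooth variety and one such hypersurface for each edge. The tensor product of the complexes (9) therefore resolves $\mathcal O_Y$ locally.

A summand in degree $b$ corresponds to a choice of a nonempty set of nodes in each chain, with $e+b$ nodes chosen in total. Keeping these nodes and smoothing all others gives a refinement with $b$ bridges.

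The local complexes are canonical up to the signs coming from an ordering of the nodes. They glue to a resolution $\mathcal O_Y\to\mathcal C^\bullet$, in which $\mathcal C^b$ is a sum over the refinements $\Gamma'$ with $b$ bridges. The summand for $\Gamma'$ is the direct image of a sign line bundle on the normalization of $\overline{S_{\Gamma'}}\cap Y$.

The stack $P_{\Gamma'}$ is a proper étale cover of this normalization. The sign bundle is trivial on it, because its nodes are labelled. The hypothesis thus gives $H^{q-b}(Y,\mathcal C^b\otimes\mathcal E)=0$ for all $b$, and the lemma follows. ∎

**4.3 Lemma.** *Let $\mathcal F$ be semi-negative over $X_{g,n}$, and let $k\ge0$. The pullback of*

$$\mathcal F\otimes\det\mathcal N\otimes\operatorname{Sym}^k\mathcal N$$

*to $P_{\Gamma'}$ is a direct sum of external products of negative bundles on the factors of (8).*

*Proof.* All bundles in the argument extend to the proper stack $X_{\Gamma'}$, and we work there. Two line bundles with isomorphic $r$-th powers differ by a finite bundle. Up to finite factors, we may therefore identify line bundles by the usual formulas on the spaces $\overline M_{g,n}$. There are three kinds to consider.

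*Monomials.* A gluing map followed by a forgetful map can be rewritten as a product of forgetful maps followed by a gluing map, after discarding the factors that become unstable. So the pullback of a monomial is an external product of monomials.

*The bundles $\omega_i$.* Suppose the $i$-th auxiliary point is the $s$-th one on an old vertex $v$. That vertex is stable without any auxiliary points. Forgetting the later points can thus be done within its own factor, and $\omega_i$ pulls back to the bundle $\omega_s$ of that factor.

A bridge is stable once its first auxiliary point is present. So the bundle $\omega_i$ of that first point pulls back to a cotangent line from $X_{0,3}$. Those of the later points pull back to $\omega_1,\dots,\omega_{m_\beta-1}$.

*The normal bundle.* The pullback of $\mathcal N$ is a sum of line bundles $\mathcal N_a$, one for each edge $a=\{h,h'\}$ of $\Gamma$. Up to a finite factor,

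$$\mathcal N_a=(\pi^*\psi_h\otimes\pi^*\psi_{h'})^{-1},$$

where $\psi_h$ and $\psi_{h'}$ live on the bases $X_{g(v),n(v)}$ of the adjacent vertex factors. Hence $\det\mathcal N\otimes\operatorname{Sym}^k\mathcal N$ pulls back to a sum of bundles $\bigotimes_a\mathcal N_a^{k_a}$ with every $k_a\ge1$. Each vertex of $\Gamma$ meets an edge, so each vertex factor receives an inverse cotangent line from its base.

Together these show that the pullback is a sum of terms, each the product of a finite bundle on $X_{\Gamma'}$ and an external product of negative line bundles. Finally, a finite bundle on a product is a sum of external products of finite bundles. Indeed, its monodromy factors through a product of finite groups, and the irreducible representations of such a product are external tensor products. ∎

*Proof of Proposition 2.5.* Let $p+q<m+c(\Gamma)$. By Lemmas 4.1 and 4.2, it suffices to show that

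$$H^{q-e-b}\Bigl(P_{\Gamma'},\ \xi^*\bigl(\Omega^p(\log)\otimes\mathcal F\otimes\det\mathcal N\otimes\operatorname{Sym}^k\mathcal N\bigr)\Bigr)=0\tag{10}$$

for all $k\ge 0$ and all refinements $\Gamma'$, where $b$ is the number of bridges.

By (2), $\xi^*\Omega^p(\log)$ has a filtration whose quotients are sums of copies of $\Omega^{p'}_{P_{\Gamma'}}(\log)$ with $p'\le p$. By Lemma 4.3, it is therefore enough to show that

$$\mathbf H^j(P_{\Gamma'},\mathcal F')=0\quad\text{for }j\le p+q-e-b$$

whenever $\mathcal F'$ is an external product of negative bundles.

The Künneth formula and Theorem 2.4 for the factors of (8) give this vanishing for

$$j<\sum_v\bigl(m_v+c(g(v))\bigr)+\sum_\beta(m_\beta-1)=m+c(\Gamma)-e-b.$$

This includes the required range, and (10) follows. ∎

## §5. The induction

Removing the whole boundary from $X_{g,n}$ gives a range one short of Theorem 2.4 when $g\ge2$. We record this estimate first. We then recover the missing degree by treating one of the original markings as an auxiliary point.

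**5.1 Lemma.** *Assume Theorem 2.4 for all types $(g',n')$ with $3g'-3+n'<3g-3+n$. Let $\mathcal F$ be a bundle on $X_{g,n+m}$. Suppose either that $\mathcal F$ is negative over $X_{g,n}$, or that it is semi-negative and $m\ge1$. Then*

$$\mathbf H^j(U^m_{g,n},\mathcal F)=0\quad\text{for }j<m+\max(g-2,0).$$

*Proof.* If $m\ge1$, then $\omega_m=\psi_{n+m}$ is a cotangent line of $X_{g,n+m}$ itself. If $m=0$, negativity supplies such a cotangent line. In both cases Theorem 2.3 gives

$$\mathbf H^j(X_{g,n+m},\mathcal F)=0\quad\text{for }j<3g-3+n+m.$$

For $(g,n)=(0,3)$ the base has no boundary, and we are done.

Otherwise, the type $(0,3)$ and all vertex types of boundary graphs have smaller dimension than $(g,n)$. Proposition 2.5 and (5) then give

$$\mathbf H^{j+1}_{\pi^{-1}(\Delta)}(\mathcal F)=0\quad\text{for }j+1<m+\max(g-1,1).$$

Apply (4). ∎

*Proof of Theorem 2.4.* We use induction on $3g-3+n$, treating all $m$ at once. For $g\le1$, including the initial case $(0,3)$, Lemma 5.1 is the required statement.

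Let $g\ge2$, and let $\mathcal F$ be negative over $X_{g,n}$. Then $n\ge1$. After relabelling, we may assume that the monomial $\Psi$ in (3) has the factor $\pi^*\psi_n$.

Regard $X_{g,n+m}$ as lying over $X_{g,n-1}$, with $m+1$ auxiliary points. For this tower the bundles $\omega_1,\dots,\omega_{m+1}$ are the former $\pi^*\psi_n,\omega_1,\dots,\omega_m$. So $\mathcal F$ is semi-negative over $X_{g,n-1}$, and Lemma 5.1 gives

$$\mathbf H^j(U^{m+1}_{g,n-1},\mathcal F)=0\quad\text{for }j<(m+1)+(g-2)=m+g-1.\tag{11}$$

The complement of $U^m_{g,n}$ in $U^{m+1}_{g,n-1}$ is the disjoint union of the loci $Y_{\Gamma_i}$, for $1\le i<n$, where the $n$-th point meets the $i$-th. The graph $\Gamma_i$ has one edge and two vertices, of types $(g,n-1)$ and $(0,3)$. Thus $c(\Gamma_i)=g$. By the induction hypothesis and Proposition 2.5,

$$\mathbf H^{j+1}_{Y_{\Gamma_i}}(\mathcal F)=0\quad\text{for }j+1<m+g.\tag{12}$$

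Now (4), (11) and (12) give $\mathbf H^j(U^m_{g,n},\mathcal F)=0$ for $j<m+g-1$. ∎

## §6. Remarks on the range

Surjectivity of (1) can fail in degree $g-2$. For $g=2$ it fails because the coarse space of $M_2$ is affine. For $g=3$ we have the following.

**6.1 Proposition.** *The space $H^1(M_3,\mathcal O)$ is infinite dimensional.*

*Proof.* We may work on the coarse space. It is a union of two affine open sets [FP12], so $H^2$ of every coherent sheaf vanishes. Hence $H^1(M_3,\mathcal O)\to H^1(B,\mathcal O_B)$ is surjective for every complete curve $B\subset M_3$.

The Satake boundary has codimension two, so general complete intersection curves in the Satake compactification lie in $M_3$. Their arithmetic genera are unbounded. ∎

We have not proved that the range in Theorem 1.1 is optimal for each individual $g\ge4$. The inequality $c(\Gamma)\ge g-1$ is an equality exactly when $\Gamma$ has no vertex of genus zero. Only those strata can contribute to the first possibly nonzero local cohomology group, $\mathbf H^{g-1}_\Delta$.

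**6.2 Question.** *Is $H^{g-2}(M_g,\mathcal O)$ infinite dimensional for every $g\ge2$?*
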